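\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{open}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\subset}{\subseteq}
\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Orth}{\mathsf{O}}
\newcommand{\PSL}{\mathsf{PSL}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\E}{\mathrel{E}}
\newcommand{\comp}[1]{{#1}^{\mathrm{c}}}
\newcommand{\tree}{\mathcal{T}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Measurable divisions of the sphere into congruent pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that for every $n \neq 3$, the $2$-sphere can be partitioned into
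$n$ Lebesgue measurable sets which are pairwise congruent under isometries.
This settles the isometric form of the measurable divisibility problem of
Mycielski and Wagon in every case but one. In the remaining case we find an
obstruction: the pieces of a partition into three congruent sets cannot be
piecewise smooth, even up to a null set. We also show that every abstract
system of congruences has a Borel realization in the action of $\PSL_2(\Z)$
on $\P^1(\R)$, which solves a problem of Conley, Marks, and Unger. Our
divisions of the sphere come from measurable perfect matchings in trees
associated to amalgams of finite groups of isometries.
\end{abstract}

\maketitle

\section{Introduction}

Many geometrical decompositions that were first built using the axiom of
choice are now known to have versions whose pieces are Baire measurable,
Lebesgue measurable, or Borel (see for instance \cite{DF}\cite{GMP}\cite{MU}).
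One of the simplest has resisted this treatment: the partition of the sphere
$S^2$ into congruent pieces.

Given a group $\Gamma$ of isometries of $S^2$, say that the sphere is
\define{$n$-divisible} with respect to $\Gamma$ if there are a set $A$ and
$\gamma_1, \ldots, \gamma_n \in \Gamma$ so that $\gamma_1 A, \ldots, \gamma_n
A$ partition $S^2$. Robinson \cite{R} showed that the sphere is $n$-divisible
with respect to the rotation group $\SO_3$ for every $n \geq 3$. Mycielski
\cite{My} asked whether the axiom of choice is needed for this, and Wagon
\cite[Question 4.15]{W} asked whether the pieces can be Lebesgue measurable
when $n = 3$. The question for general $n$ is recorded in \cite{CMU}, and
\cite{GIP} lists every case $n \geq 3$ as open. Problems of this kind are
studied both for $\SO_3$ and for the full isometry group $\Orth_3$ (see
\cite{A}\cite{D}), and we will work with $\Orth_3$.

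The pieces can be taken to be Baire measurable, by work of Dougherty and
Foreman \cite{DF}, Dougherty \cite{D}, and Conley, Marks, and Unger
\cite{CMU}. For Lebesgue measure the published results are negative. Of
course, $n$ half-open lunes partition the sphere with its poles removed. The
whole difficulty is that no point may be omitted or covered twice. Isometries
preserving an axis cannot work when $n \geq 3$, since they would divide the
two poles into $n$ equal parts. Conley, Greb\'ik, and Pikhurko \cite{CGP}
showed that rotations generating a finite group cannot work either. They also
showed that generic rotations admit no measurable division even up to a null
set, and this was strengthened in \cite{GIP}. So the group must be large, and
yet it must satisfy special relations.

Call a subset of $S^2$ \define{negligible} if it is both null and meager. Our
main result is the following.

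\begin{thm}\label{main}
  Suppose $n \neq 3$ is a positive integer. Then the $2$-sphere can be
  partitioned into $n$ Lebesgue measurable sets that are pairwise congruent
  under $\Orth_3$. Moreover, each piece can be taken to be the union of a
  Borel set and a negligible set.
\end{thm}

The main case is when $n$ is odd. Here we look for a piece which has more
symmetry than the partition. Suppose $K$ is a finite group permuting $n$ sets
$t_1 A, \ldots, t_n A$ that partition almost all of the sphere, and $A$ is
also invariant under an involution $h \notin K$. Finding such an $A$ amounts
to finding a measurable perfect matching in an $n$-regular forest, which we
do using a spectral gap. We may now replace some of the $t_i$ by $t_i h$
without changing the partition. The replacement does matter on the orbits
where no such $A$ exists, such as the orbit of the poles. There it gives us a
new local problem on a tree, and we show that the replacements can be chosen
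so that this problem has a solution. The use of matchings and spectral gaps
for measurable decompositions of the sphere goes back to Grabowski,
M\'ath\'e, and Pikhurko \cite{GMP}.

When $n$ is even, our pieces are ordinary lunes up to a negligible set.
Nothing of the sort can happen when $n = 3$. Say that a set $D \subset S^2$
is \define{piecewise smooth} if it is the closure of its interior, and its
boundary is a finite union of regular $C^2$ arcs which meet only at their
endpoints. We do not require $D$ to be connected.

\begin{thm}\label{three}
  Suppose the $2$-sphere is partitioned into three sets that are pairwise
  congruent under $\Orth_3$. Then none of them differs from a piecewise
  smooth set by a null set.
\end{thm}

Since the pieces may be arbitrary on a null set, they have no Euler
characteristic to which one could appeal. The proof instead uses a duality
which is special to three pieces.

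These theorems stop short of Wagon's question in two ways. We do not decide
the case $n = 3$, and except when $n = 5$ our congruences include isometries
that reverse orientation. (For odd $n \geq 7$, exactly three of them do.)

\begin{open}
  Is the $2$-sphere $3$-divisible with Lebesgue measurable pieces with
  respect to $\Orth_3$? If $n \geq 7$ is prime, is it $n$-divisible with
  Lebesgue measurable pieces with respect to $\SO_3$?
\end{open}

Divisibility is an instance of a more general notion. Identify $n$ with
$\{0, \ldots, n-1\}$. An \define{abstract system of congruences} on $n$ is an
equivalence relation $E$ on the nonempty proper subsets of $n$ such that $U
\E V$ implies $\comp{U} \E \comp{V}$. A \define{realization} of $E$ in a
group action is a partition $A_0, \ldots, A_{n-1}$ of the space such that
whenever $U \E V$, some group element maps $\bigcup_{i \in U} A_i$ onto
$\bigcup_{i \in V} A_i$. Conley, Marks, and Unger showed that the systems
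they call non-complementing and non-expanding have Borel realizations in the
action of $\PSL_2(\Z)$ on the projective line. They asked for a
characterization of the systems having such a realization \cite[Open Problem
1.6]{CMU}. It turns out that there is no restriction.

\begin{thm}\label{psl2}
  Every abstract system of congruences can be realized in the action of
  $\PSL_2(\Z)$ on $\P^1(\R)$ by Borel pieces, each having nonempty interior.
\end{thm}

\section{Preliminaries}

We write $\mu$ for normalized Lebesgue measure on $S^2$, and $-1$ for the
antipodal map, so $\Orth_3 = \SO_3 \times \{\pm 1\}$. A \define{half-turn} is
a rotation of order $2$. We let $p = (0,0,1)$ be the north pole. If a group
$\Gamma$ acts on $X$, then $\Gamma_x$ is the stabilizer of $x$. If $T \subset
\Gamma$ is finite, we say that $A \subset X$ is a \define{$T$-tile} of $X$ if
the sets $tA$ for $t \in T$ partition $X$. A union of $T$-tiles of disjoint
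$\Gamma$-invariant sets is a $T$-tile of their union.

We will use the following three results. The first is stated in \cite{BG} for
$\mathsf{SU}_2$, and our version follows by lifting the rotations.

\begin{thm}[Bourgain--Gamburd \cite{BG}]\label{gap}
  Suppose $g_1, g_2 \in \SO_3$ have algebraic entries and freely generate a
  free group. Then there is $\delta > 0$ so that $\max_i \|g_i f - f\|_2 \geq
  \delta \|f\|_2$ for every $f \in L^2(S^2,\mu)$ of mean zero.
\end{thm}

\begin{thm}[Conley--Miller \cite{CM}, see also {\cite[Section 6]{CMU}}]
\label{baire}
  An acyclic locally finite Borel graph of degree at least $3$ on a Polish
  space has a Borel perfect matching on an invariant comeager Borel set.
\end{thm}

Given a matching $M$, a walk is \define{alternating} if its edges are
alternately in and out of $M$. An alternating path between two distinct
uncovered vertices is \define{augmenting}. Flipping its edges gives a
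matching that also covers these two vertices.

\begin{lemma}[Elek--Lippner \cite{EL}]\label{elek}
  Suppose $M$ is a Borel matching in a bounded degree Borel graph, and $l
  \geq 1$. By successively flipping Borel families of disjoint augmenting
  paths of length at most $l$, changing each edge finitely often, we can
  obtain a Borel matching with no augmenting path of length at most $l$.
\end{lemma}

Our groups will be of the following kind. See \cite{Se} for background on
amalgamated products and their trees.

\begin{defn}
  An \define{amalgam of degree $n \geq 3$} consists of a finite group $K \leq
  \Orth_3$, a subgroup $K_0$ of index $n$, and an involution $h \in \Orth_3
  \setminus K$ normalizing $K_0$, with the following properties. The entries
  of $h$ and of the elements of $K$ are algebraic, and if $H = K_0 \cup K_0
  h$, then the group $\Gamma = \langle K, h \rangle$ is the amalgamated
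  product $K *_{K_0} H$.

  A \define{template} for the amalgam is a set $T = T_0 \cup T_1 h$, where
  $T_0, T_1 \subset K$ are disjoint and $T_0 \cup T_1$ contains exactly one
  element of each left coset of $K_0$. Note that $|T| = n$.
\end{defn}

The group $\Gamma$ acts on the right on an $n$-regular tree $\tree$. The
vertices of $\tree$ are the cosets $K\gamma$. The \define{half-edges} at a
vertex are the cosets $K_0\gamma$ that it contains, and the half-edges $e$
and $he$ together form an edge. In particular, $\Gamma$ has a nonabelian free
subgroup of finite index.

We need two examples. Amalgams of finite rotation groups are studied in
\cite{RS}, and the arguments below are versions of \'Swierczkowski's
reduction modulo a prime \cite{Sw}.

\begin{lemma}\label{dihedral_amalgam}
  Suppose $n \geq 3$ is odd. Let $\rho$ be the rotation by $2\pi/n$ about the
  $z$-axis, let $\sigma$ be the half-turn about the $x$-axis, and let $K =
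  \langle \rho, \sigma, -1 \rangle$ and $K_0 = \{\pm 1, \pm \sigma\}$. Then
  there is a half-turn $h$ commuting with $K_0$ so that $K, K_0, h$ is an
  amalgam of degree $n$.
\end{lemma}
\begin{proof}
  Choose a prime $q = a^2 + b^2$ not dividing $2n$, with $a, b \in \Z$. Let
  $h$ be the half-turn about the column vector $w = (0,a,b)$, so $qh =
  2ww^{t} - q$. It commutes with $\sigma$ since their axes are perpendicular.
  It suffices to show that $\gamma = h k_1 h \cdots h k_l h$ is not in $K$
  whenever $l \geq 0$ and $k_1, \ldots, k_l \in K \setminus K_0$.

  Let $\mathfrak{q}$ be a prime above $q$ in $\Q(e^{2\pi i/4n})$. The
  elements of $K$ are $\mathfrak{q}$-integral, and
  \[ q^{l+1}\gamma \equiv 2^{l+1} (w^t k_1 w) \cdots (w^t k_l w)\, ww^t
  \pmod{\mathfrak{q}}. \]
  Each $k_i$ lies in $\rho^j K_0$ for some $0 < j < n$, and $K_0$ maps $w$ to
  $\pm w$. So
  \[ \pm w^t k_i w = a^2\cos(2\pi j/n) + b^2 \equiv a^2(\cos(2\pi j/n) - 1).\]
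  This is nonzero modulo $\mathfrak{q}$, since $2 - 2\cos(2\pi j/n) = |1 -
  e^{2\pi i j/n}|^2$ divides $n^2$. Hence $\gamma$ is not
  $\mathfrak{q}$-integral.
\end{proof}

\begin{lemma}\label{icosahedral_amalgam}
  There is an amalgam of degree $5$ contained in $\SO_3$ in which $K$, $K_0$,
  and $H$ are isomorphic to $A_5$, $A_4$, and $S_4$.
\end{lemma}
\begin{proof}
  Let $\phi$ be the golden ratio, and let $K$ be the rotation group of the
  icosahedron whose vertices are the cyclic permutations of $(\pm 1, 0, \pm
  \phi)$. Let $K_0$ consist of the cyclic permutations of the coordinates
  composed with an even number of sign changes, and let $h(x,y,z) =
  (-x,z,y)$. Then $H$ is the rotation group of the cube. Since $K$ is
  $2$-transitive on $K/K_0$, we have $K \setminus K_0 = K_0 g K_0$, where
  \[ g = \frac{1}{2}\begin{pmatrix} 1 & -\phi & \phi^{-1} \\ \phi & \phi^{-1}
  & -1 \\ \phi^{-1} & 1 & \phi \end{pmatrix} \]
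  is a rotation of order $5$ about $(1,0,\phi)$.

  In $\Z[\phi]/2 \cong \F_4$ we have $2g \equiv uu^t$, where $u =
  (1,\phi,\phi^2)$. Each element of $K_0$ multiplies $u$ by a nonzero scalar,
  and $u^t h u \equiv 1$. So if $l \geq 1$ and $k_1, \ldots, k_l \in K
  \setminus K_0$, then $2^l k_1 h k_2 \cdots h k_l$ is congruent to a nonzero
  multiple of $uu^t$. Hence $k_1 h k_2 \cdots h k_l$ is not an integer matrix,
  and so it is not in $H$.
\end{proof}

\section{Measurable tiles from perfect matchings}

In this section we tile all of the sphere except for a negligible set. We
begin with a matching lemma, which is a small variation on the argument of
Lyons and Nazarov \cite{LN}. Cs\'oka and Lippner \cite{CL} treat the much
harder case of graphs with odd cycles.

\begin{lemma}\label{matching}
  Suppose $G$ is an acyclic $n$-regular Borel graph which preserves a Borel
  probability measure $\nu$. Suppose the operator $P$ that averages a
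  function over the neighbors of each vertex has norm $\lambda < 1$ on the
  mean zero functions in $L^2(\nu)$. Then $G$ has a Borel perfect matching on
  an invariant conull Borel set.
\end{lemma}
\begin{proof}
  Suppose $O$ is an independent Borel set of measure $a$, and let $N(O)$ be
  its set of neighbors. Then $a \leq 1/2$ since $G$ is regular. The function
  $P1_O$ is supported on $N(O)$, so by the Cauchy--Schwarz inequality
  \[ a^2 \leq \nu(N(O)) \|P1_O\|_2^2 \leq \nu(N(O))\,(a^2 + \lambda^2(a -
  a^2)). \]
  Hence $\nu(N(O)) \geq c\,\nu(O)$, where $c = 2/(1+\lambda^2) > 1$.

  Now suppose $M$ is a Borel matching with no augmenting path of length at
  most $4k+1$. Let $O_j$ be the set of vertices that can be reached from an
  uncovered vertex by an alternating path of even length at most $2j$. We
  claim that $O_j$ is independent for $j \leq k$. Suppose $x,y \in O_j$ are
  adjacent. If the edge $xy$ is not in $M$, use it to join the paths that
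  reach $x$ and $y$. If it is in $M$, then both paths end with this edge, and
  we join them by overlapping their last edges. Either way we get an
  alternating walk of odd length at most $4k+1$ between uncovered vertices.
  An alternating walk never backtracks and $G$ is acyclic, so this walk is an
  augmenting path, which is a contradiction.

  It follows that for $j \leq k$, every vertex of $N(O_j)$ is covered by $M$,
  and its partner is in $O_{j+1}$. So $\nu(O_{j+1}) \geq c\,\nu(O_j)$, and
  the set $O_0$ of uncovered vertices has measure at most $c^{-k}$.

  Use Lemma~\ref{elek} to construct Borel matchings $M_0, M_1, \ldots$ so
  that $M_k$ has no augmenting path of length at most $4k+1$, and $M_{k+1}$
  is obtained from $M_k$ by flipping paths of length at most $4k+5$. The
  endpoints of these paths are distinct vertices not covered by $M_k$, so the
  paths meet a set of measure at most $(4k+6)c^{-k}$. By the Borel--Cantelli
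  lemma, almost every vertex eventually has a fixed partner. The limit is our
  desired matching.
\end{proof}

\begin{lemma}\label{generic_tile}
  Suppose $T$ is a template for an amalgam. Then there is a
  $\Gamma$-invariant Borel set $C \subset S^2$ with negligible complement
  which has a Borel $T$-tile.
\end{lemma}
\begin{proof}
  Let $F$ be the set of points with trivial stabilizer in $\Gamma$. It is a
  conull dense $G_\delta$ set. Let $G$ be the graph on the Polish space of
  $K$-orbits in $F$ in which $Kx$ is adjacent to $Khx$ for each $x \in F$.
  Each connected component of $G$ is a copy of $\tree$, and $G$ preserves the
  image of $\mu$.

  Identify functions on the vertices of $G$ with $K$-invariant functions on
  $F$. Then the averaging operator is $P = \Pi h$, where $\Pi$ is the
  orthogonal projection onto the $K$-invariant functions. Suppose $f$ is a
  $K$-invariant unit vector of mean zero with $\|Pf\|_2 \geq 1 - \epsilon$.
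  Then $\|hf - \Pi hf\|_2 \leq \sqrt{2\epsilon}$, so each element of $K \cup
  hKh$ moves $f$ by at most $2\sqrt{2\epsilon}$. This set generates a
  subgroup of index at most $2$ in $\Gamma$, which therefore contains two
  rotations that freely generate a free group. By Theorem~\ref{gap},
  $\epsilon$ is bounded away from $0$. So Lemma~\ref{matching} applies to
  $G$.

  Use the matching from Theorem~\ref{baire} on an invariant comeager set, and
  the matching from Lemma~\ref{matching} on the rest of an invariant conull
  set. We obtain a $\Gamma$-invariant Borel set $C \subset F$ with negligible
  complement and a Borel perfect matching $M$ of the $K$-orbits in $C$. Let
  $A$ be the set of $x \in C$ such that $M$ matches $Kx$ with $Khx$. Then $A$
  meets each $K$-orbit in $C$ in exactly one $K_0$-orbit, so $A$ is a $(T_0
  \cup T_1)$-tile of $C$. Since $hA = A$, it is also a $T$-tile of $C$.
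\end{proof}

\section{Tiling orbits with nontrivial stabilizers}

Fix an amalgam and a template $T = T_0 \cup T_1 h$. By
Lemma~\ref{generic_tile} and the axiom of choice, we are left with showing
that every $\Gamma$-orbit has some $T$-tile. We translate this into a local
problem on $\tree$.

\begin{defn}
  A \define{state} at a vertex $v$ of $\tree$ is a pair $(U,V)$ of subsets of
  the coset $v$ such that the sets $tU$ for $t \in T_0$ and $tV$ for $t \in
  T_1$ partition $v$. Suppose $e$ is a half-edge at $v$, and $he$ is a
  half-edge at $v'$. States $(U,V)$ at $v$ and $(U',V')$ at $v'$
  \define{agree} if
  \[ V' \cap he = h(U \cap e) \quad \text{and} \quad U' \cap he = h(V \cap
  e). \]
  A family of states is \define{closed} if it is invariant under right
  translation by $\Gamma$, and for each state in the family and each adjacent
  vertex, some state in the family at that vertex agrees with it.
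\end{defn}

For example, if $e$ is a half-edge then $(e,e)$ is a state. We call these
states \define{standard}. They form a closed family, and assigning them to
the vertices so that neighbors agree is the same as choosing a perfect
matching of $\tree$.

\begin{lemma}\label{extension}
  Suppose $x \in S^2$ and $\Lambda = \Gamma_x$. Suppose $Y$ is a nonempty
  $\Lambda$-invariant subtree of $\tree$, and $\Lambda$ acts freely on the
  vertices outside $Y$. Suppose there is a $\Lambda$-equivariant assignment
  of states from some closed family to the vertices of $Y$, so that the
  states at adjacent vertices agree. Then $\Gamma x$ has a $T$-tile.
\end{lemma}
\begin{proof}
  We extend the assignment to $\tree$ by induction on the distance from $Y$.
  A vertex at distance $j+1$ has one neighbor at distance $j$, and all its
  other neighbors are further away. Choose one such vertex in each
  $\Lambda$-orbit, give it a state from the family which agrees with that
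  neighbor, and translate by $\Lambda$.

  Let $(U_v,V_v)$ be the state at $v$, and let $B = \bigcup_v U_v$. Since
  adjacent states agree, $hB = \bigcup_v V_v$. So $B$ is a $T$-tile of
  $\Gamma$ by the definition of a state. Since $B\Lambda = B$, the set $Bx$
  is a $T$-tile of $\Gamma x$.
\end{proof}

Standard states suffice for most orbits.

\begin{lemma}\label{tame}
  Suppose that for each $y \in \Gamma x$, the group $K_y$ is either trivial,
  or is generated by an involution that fixes exactly one right coset of
  $K_0$ in $K$. Then $\Gamma x$ has a $T$-tile.
\end{lemma}
\begin{proof}
  Let $\Lambda = \Gamma_x$. The stabilizer in $\Lambda$ of the vertex
  $K\gamma$ is $\gamma^{-1}K_{\gamma x}\gamma$. So if a nontrivial element of
  $\Lambda$ fixes some vertex, then the vertices it fixes are exactly the two
  ends of an edge.

  Now $\Lambda$ embeds in $\Orth_2$, so it is virtually abelian. It is also
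  virtually free, and hence finite or virtually $\Z$. So it preserves a
  vertex, an edge, or a bi-infinite line, and in the first case it also
  preserves an edge.

  Case 1: $\Lambda$ preserves an edge. Let $Y$ be this edge, and match its
  two ends.

  Case 2: $\Lambda$ preserves a line $L$. If the stabilizer of $v \in L$ is
  nontrivial, then the edge it fixes is not in $L$, since otherwise it would
  fix $L$ pointwise. So we can equivariantly match each $v \in L$ to a
  neighbor outside $L$. Let $Y$ be the union of $L$ and these edges.

  In both cases, an element of $\Lambda$ fixing a vertex outside $Y$ fixes
  the nearest vertex of the invariant edge or line, and also the partner of
  that vertex. It fixes three vertices and so is trivial. Now apply
  Lemma~\ref{extension} to the standard states given by the matching of $Y$.
\end{proof}

\section{Dividing the sphere}

In this section we prove Theorem~\ref{main}. The heart of the proof is the
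choice of a template for which the orbit of the poles can be tiled.

\begin{lemma}\label{odd}
  Suppose $n \geq 7$ is odd. Then the amalgam of
  Lemma~\ref{dihedral_amalgam} has a template $T$ such that every
  $\Gamma$-orbit has a $T$-tile.
\end{lemma}
\begin{proof}
  Let
  \[ T_1 = \{1, -\rho^3\} \quad \text{and} \quad T_0 = T_1\rho\sigma \,\cup\,
  T_1\rho^2\sigma \,\cup\, \{\rho^6, \ldots, \rho^{n-1}\}. \]
  The first three of these sets represent the cosets $\rho^j K_0$ for $j \in
  \{0,3\}$, $j \in \{1,4\}$, and $j \in \{2,5\}$. So $T = T_0 \cup T_1 h$ is
  a template.

  Suppose $y \neq \pm p$. Since $n$ is odd, no element $\pm\rho^j$ other than
  the identity fixes $y$. So $K_y$ is trivial or is generated by one
  involution $\pm\rho^j\sigma$. Such an involution acts on the cosets
  $K_0\rho^i$ as a reflection of $\Z/n\Z$, which has exactly one fixed point.
  By Lemma~\ref{tame}, it remains to tile $\Gamma p$, which contains $-p$.

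  Let $\Lambda = \Gamma_p$. This group normalizes $\langle\rho\rangle$, and
  $K$ is the only vertex fixed by $\rho$, so $\Lambda \leq K$. Hence $\Lambda
  = \langle \rho, s \rangle$, where $s = -\sigma$. Let $Y$ consist of the
  vertex $K$ and its neighbors. Then $\Lambda$ is transitive on these
  neighbors, and the stabilizer of the neighbor $Kh$ is $\langle s \rangle$.
  Since $s$ fixes just one half-edge at $Kh$, we see that $\Lambda$ acts
  freely outside $Y$.

  For $j \in \Z/n\Z$, write $[j]^{\pm}$ for the coset $\pm\rho^j\langle s
  \rangle$. These $2n$ cosets partition $K$, and $\sigma[j]^{\pm} =
  [-j]^{\mp}$. We claim that the following are states at the vertex $K$:
  \[ S_0 = (K_0,K_0), \qquad S_1 = (\emptyset,\Lambda), \qquad S_2 =
  \bigl([0]^+ \cup [1]^-,\ [2]^+ \cup [3]^+\bigr). \]
  The first is standard. The second is a state since $\Lambda$ has index $2$
  in $K$ and does not contain $-\rho^3$. For $S_2 = (U,V)$, we have
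  \[ \rho\sigma U = [1]^- \cup [0]^+, \qquad \rho^2\sigma U = [2]^- \cup
  [1]^+, \qquad V = [2]^+ \cup [3]^+. \]
  The images of these sets under $-\rho^3$ are
  \[ [4]^+ \cup [3]^-, \qquad [5]^+ \cup [4]^-, \qquad [5]^- \cup [6]^-. \]
  So far we have covered each of $[0]^+, \ldots, [5]^+$ and $[1]^-, \ldots,
  [6]^-$ once. The sets $\rho^6 U, \ldots, \rho^{n-1}U$ cover the remaining
  cosets $[6]^+, \ldots, [n-1]^+$ and $[7]^-, \ldots, [n]^-$ once each. This
  proves the claim.

  Next we show that the translates of $S_0, S_1, S_2$ form a closed family.
  Define the \define{label} of a state $(U,V)$ at $\gamma$ to be the pair
  $(U\gamma^{-1} \cap K_0,\ V\gamma^{-1} \cap K_0)$. Since $h$ commutes with
  $K_0$, states at $K\gamma$ and $Kh\gamma$ agree exactly when the label of
  the second at $h\gamma$ is the reverse of the label of the first at
  $\gamma$. So we must check that the set of labels which occur is closed
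  under reversal, and it is enough to do this up to right translation by
  $K_0$. Note that $[j]^{\pm} = \{\pm\rho^j, \pm s\rho^{-j}\}$, and the
  residues $0, \pm 1, \pm 2, \pm 3$ are distinct since $n \geq 7$. Hence, up
  to translation, the labels at $\rho^j$ are as follows.
  \[
  \begin{array}{c|c|c}
  \text{state} & j & \text{label} \\ \hline
  S_0 & 0 & (K_0,K_0) \\
  S_0 & \text{otherwise} & (\emptyset,\emptyset) \\
  S_1 & \text{all} & (\emptyset,\{1,s\}) \\
  S_2 & 0 & (\{1,s\},\emptyset) \\
  S_2 & \pm 1 & (\{1\},\emptyset) \\
  S_2 & \pm 2, \pm 3 & (\emptyset,\{1\}) \\
  S_2 & \text{otherwise} & (\emptyset,\emptyset)
  \end{array}
  \]
  This list is closed under reversal.

  Finally, assign $S_1$ to the vertex $K$, and assign $S_2 h$ to the vertex
  $Kh$. These states agree by the table. The first is $\Lambda$-invariant and
  the second is $s$-invariant, so this extends to a $\Lambda$-equivariant
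  assignment on $Y$. Now apply Lemma~\ref{extension}.
\end{proof}

The template above has no room for five pieces. Here we use the icosahedron.

\begin{lemma}\label{five}
  The amalgam of Lemma~\ref{icosahedral_amalgam} has a template $T$ such that
  every $\Gamma$-orbit has a $T$-tile.
\end{lemma}
\begin{proof}
  Identify $K$ with the alternating group on $\{1,\ldots,5\}$ so that $K_0$
  is the stabilizer of $5$. Let $c = (1\,2\,3)$ and $\tau = (1\,2)(4\,5)$,
  and fix $k \in K$ with $k(5) = 3$. Our template is given by $T_0 = \{k, ck,
  c^2k\}$ and $T_1 = \{1,\tau\}$.

  Give the half-edge $K_0 y$ the number $y^{-1}(5)$, and identify $y \in K$
  with the triple $(y^{-1}(3), y^{-1}(4), y^{-1}(5))$. Every triple of
  distinct numbers occurs once, and right multiplication by $z \in K$ applies
  $z^{-1}$ to its entries. If $y = (l,i,j)$, then $\langle c \rangle y$
  consists of the three triples $(*,i,j)$, and $\tau y = (l,j,i)$. Also, $y$
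  is in the half-edge $j$, and $k^{-1}y$ is in the half-edge $l$. So we
  obtain a state $(U,V)$ by doing one of the following for each unordered
  pair $\{i,j\}$:
  \begin{enumerate}
  \item Put one triple $(*,i,j)$ and one triple $(*,j,i)$ into $kU$.
  \item For each $l \notin \{i,j\}$, put one of $(l,i,j)$ and $(l,j,i)$ into
  $V$.
  \end{enumerate}
  Suppose we use (2) for the pairs containing $5$, and (1) for the others.
  Then we can choose independently whether each triple $(5,i,j)$ is in $kU$,
  and whether each triple $(l,i,5)$ is in $V$. That is, the intersections of
  $U$ and $V$ with the half-edge $5$ can be prescribed arbitrarily. Hence the
  family of all states is closed.

  Fix $x \in S^2$. The group $\Lambda = \Gamma_x$ consists of rotations about
  one axis, so it is abelian. Its vertex stabilizers are cyclic of order $1$,
  $2$, $3$, or $5$. If the orders $3$ and $5$ do not occur, then
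  Lemma~\ref{tame} applies.

  Case 1: some vertex stabilizer has order $5$. We may assume the vertex is
  $K$. It is the only vertex fixed by this stabilizer, so $\Lambda \leq K$
  has order $5$ and acts freely on all other vertices. Left multiplication by
  $\tau$ fixes no coset $y\Lambda$. Let $V$ be the union of one coset from
  each pair $\{y\Lambda, \tau y\Lambda\}$. Then $(\emptyset,V)$ is a
  $\Lambda$-invariant state, and we apply Lemma~\ref{extension}.

  Case 2: some vertex stabilizer is generated by an element $\lambda$ of
  order $3$. At each vertex that it fixes, $\lambda$ fixes exactly two
  half-edges. So its fixed set is a $\Lambda$-invariant line $Y$. Every
  vertex of $Y$ has stabilizer $\langle\lambda\rangle$, and so $\Lambda$ acts
  freely outside $Y$. An element of $\Lambda$ reversing $Y$ would have to
  flip an edge. This is impossible, since a subgroup of order $3$ in $H \cong
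  S_4$ is its own centralizer. So we can fix a $\Lambda$-invariant
  orientation of $Y$.

  Write each $v \in Y$ as $K\gamma_v$, so that when we identify $v$ with $K$
  using $\gamma_v$, the half-edge $5$ points forward and the half-edge $4$
  points backward. Then $\langle\lambda\rangle$ acts at $v$ as $\langle c
  \rangle$. The set $\beta_v = \langle c \rangle\gamma_v$, which consists of
  the triples $(l,4,5)$, does not depend on the choice of $\gamma_v$. Let
  $\alpha_v = h\beta_u$, where $u$ is the predecessor of $v$. This is a
  $\lambda$-orbit in the backward half-edge of $v$. We want a
  $\lambda$-invariant state $(U,V)$ at $v$ which meets the forward half-edge
  in $(\emptyset,\beta_v)$ and the backward half-edge in
  $(\alpha_v,\emptyset)$. Such states agree along $Y$. We can then choose one
  for a single vertex in each $\Lambda$-orbit, translate, and apply
  Lemma~\ref{extension}.

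  The set $k\alpha_v$ is a $\langle c \rangle$-orbit of triples $(4,i,j)$.
  For the three corresponding pairs $\{i,j\}$ use (1), choosing $(4,i,j)$ and
  some $(l,j,i)$ with $l \leq 3$. For the pair $\{4,5\}$ use (2), choosing
  the triples $(l,4,5)$. For all other pairs use (2), choosing triples whose
  last entry is at most $3$. These choices can be made $\langle c
  \rangle$-invariantly, since $\langle c \rangle$ acts freely on the pairs
  other than $\{4,5\}$. This gives the desired state.
\end{proof}

For an even number of pieces we do not need matchings, since half of the
lunes form a hemisphere which can be turned through any angle.

\begin{lemma}\label{even}
  Suppose $n = 2m$. Then there are a set $T \subset \Orth_3$ of size $n$ and
  a $T$-tile of $S^2$ which differs from an open lune by a subset of a
  countable union of great circles.
\end{lemma}
\begin{proof}
  Let $\rho$ be the rotation by $2\pi/n$ about the $z$-axis, and let $R(t)$
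  be the rotation by $t$ about the $y$-axis. Fix $\theta$ with $e^{i\theta}$
  transcendental, and let $g = -R(\theta)$ and $\Gamma = \langle \rho, g
  \rangle$. Let $B = \{1,\rho,\ldots,\rho^{m-1}\}$ and $T = B \cup gB$. It
  suffices to find $W \subset S^2$ with $gW = S^2 \setminus W$, and a set $A$
  whose translates by $B$ partition $W$.

  We claim that if $\gamma \in \Gamma$ and $\gamma p = \epsilon p$ for
  $\epsilon = \pm 1$, then $\det\gamma = 1$. Write $\gamma$ as a word in
  $\rho$ and $g$, and let $\gamma(t)$ be the result of replacing $g$ with
  $-R(t)$. Its entries are Laurent polynomials in $e^{it}$ with algebraic
  coefficients, so $\gamma(t)p = \epsilon p$ for all $t$. Taking $t = \pi$
  gives $\epsilon = 1$, since $-R(\pi)$ fixes $p$. Taking $t = 0$ gives
  $\epsilon = \det\gamma$.

  On the countable set $Y = \Gamma\{p,-p\}$, let $W$ consist of the points
  $\pm\gamma p$ with $\det\gamma = -1$. By the claim, $g$ exchanges this set
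  with its complement in $Y$, and it contains neither pole. So it is a union
  of $\rho$-orbits of size $n$. From each of them, put two points $x$ and
  $\rho^m x$ into $A$.

  Let $C$ be the great circle $y = 0$. On $C$, the map $g$ is a rotation of
  infinite order, and $\rho^m$ is the reflection fixing $\pm p$. A word of
  odd length in $g^{\pm 1}$ and $\rho^m$ acts on $C$ either as an odd power
  of $g$, or as $g^{2j}\rho^m = g^j\rho^m g^{-j}$ for some $j$. Neither has a
  fixed point outside $Y$. So by the axiom of choice there is $C' \subset C
  \setminus Y$ which both $g$ and $\rho^m$ exchange with its complement in $C
  \setminus Y$. Outside $Y$, let $W$ be the union of $C'$ and the open
  hemisphere $y > 0$. Then $gW = S^2 \setminus W$. Each $\rho$-orbit outside
  $Y$ meets $W$ in exactly $m$ consecutive points, and we put the first of
  them into $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}.]
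  The case $n = 1$ is trivial, and Lemma~\ref{even} covers even $n$. If $n
  \geq 5$ is odd, take the template $T$ from Lemma~\ref{odd} or
  Lemma~\ref{five}. By Lemma~\ref{generic_tile}, there is a Borel $T$-tile of
  an invariant Borel set $C$ with negligible complement. Add to it a $T$-tile
  of each orbit outside $C$. The result is a $T$-tile of $S^2$, and its
  translates by $T$ are our $n$ pieces.
\end{proof}

\section{An obstruction for three pieces}

The number three is special because any two isometries of the sphere are
simultaneously conjugate to their inverses. This classical fact turns a
division into a dual division, which we can pair with the corners of a piece.

\begin{lemma}\label{duality}
  Suppose $a,b \in \Orth_3$ and $A, aA, bA$ partition $S^2$. Suppose $\kappa$
  is a finitely supported function from $S^2$ to an abelian group, and
  $\kappa(x) + \kappa(a^{-1}x) + \kappa(b^{-1}x) = 0$ for all $x$. Then
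  $\sum_x \kappa(x) = 0$.
\end{lemma}
\begin{proof}
  Each of $a$ and $b$ is $\pm 1$ times a rotation. Let $\iota$ be the
  half-turn about a line perpendicular to the axes of both rotations. Then
  $\iota a\iota = a^{-1}$ and $\iota b\iota = b^{-1}$. Applying $\iota$ to
  our partition, we see that $A', a^{-1}A', b^{-1}A'$ partition $S^2$, where
  $A' = \iota A$. Hence
  \[ \sum_{x \in S^2} \kappa(x) = \sum_{x \in A'} \bigl(\kappa(x) +
  \kappa(a^{-1}x) + \kappa(b^{-1}x)\bigr) = 0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}.]
  Suppose for a contradiction that $A, aA, bA$ partition $S^2$, and $A$
  differs from a piecewise smooth set $D$ by a null set. Then $\area(D) =
  4\pi/3$. The Lebesgue density $\theta(x)$ of $D$ exists at every point, and
  \[ \theta(x) + \theta(a^{-1}x) + \theta(b^{-1}x) = 1 \quad \text{for all }
  x \in S^2. \tag{*} \]
  Let $Q$ be the finite set of endpoints of the arcs bounding $D$. We have
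  $\theta = 1/2$ on $\partial D \setminus Q$, and $\theta \in \{0,1\}$ off
  $\partial D$. At $x \in Q$, the number $2\pi\theta(x)$ is the sum of the
  interior angles of $D$ at $x$. So the function $\kappa = 2\theta \bmod 1$,
  with values in $\R/\Z$, is supported on $Q$. By (*) and
  Lemma~\ref{duality}, $\sum_x \kappa(x) = 0$.

  Let $I$ be the integral over $\partial D$ of its geodesic curvature, taken
  with respect to the inward normal. We claim that $I = 0$. By (*), all but
  finitely many points lying on one of the boundaries of $D$, $aD$, $bD$ lie
  on exactly two of them. There the two inward normals are opposite, since
  the interiors are disjoint. Two tangent $C^2$ arcs have the same curvature
  vector at any point of their intersection which is not isolated, and there
  are only countably many isolated points. So the integrals for $D$, $aD$,
  and $bD$ sum to zero. They are all equal to $I$, which proves the claim.

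  By the Gauss--Bonnet theorem, $\area(D) + I$ plus the sum of the exterior
  angles of $D$ is in $2\pi\Z$. Each exterior angle is $\pi$ minus an
  interior angle. Hence
  \[ \frac{4\pi}{3} = \area(D) + I \equiv \sum_{x \in Q} 2\pi\theta(x)
  \pmod{\pi}. \]
  That is, $\sum_x \kappa(x) = 1/3$ in $\R/\Z$, which is a contradiction.
\end{proof}

\section{Borel realizations for $\PSL_2(\Z)$ acting on $\P^1(\R)$}

We identify $\P^1(\R)$ with $\R \cup \{\infty\}$, where $\PSL_2(\Z)$ acts by
fractional linear transformations. The proof in \cite{CMU} colors long paths
whose ends have already been colored, and this is where non-expansion is
needed. We will instead color the space by recursion along a function, and
arrange for this recursion to stop. We use the following lemma.

\begin{lemma}[{\cite[Lemma 4.1]{CMU}}]\label{recurrent}
  Suppose $f$ is a bounded-to-one Borel function from a standard Borel space
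  to itself with no periodic points, and $r \geq 1$. Then there is a Borel
  set meeting every forward orbit of $f$, whose points have pairwise distance
  greater than $r$ in the graph generated by $f$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{psl2}.]
  Let $E$ be an abstract system of congruences on $n$. We first choose
  generators for $E$. Consider the equivalence relation which relates $U$ to
  $V$ when $U \E V$ or $U \E \comp{V}$. In each of its classes, choose sets
  $U_0 \E U_1 \E \cdots \E U_j$, one from each complementary pair in the
  class. For $1 \leq i \leq j$, introduce \define{letters} $g$ and $g^{-1}$
  with $X(g) = Y(g^{-1}) = U_{i-1}$ and $Y(g) = X(g^{-1}) = U_i$. If $U_0 \E
  \comp{U_0}$, also introduce a letter $g = g^{-1}$ with $X(g) = U_0$ and
  $Y(g) = \comp{U_0}$. The pairs $(X(g),Y(g))$ generate $E$ under
  complements, symmetry, and transitivity.

  Say a pair of letters $(g,g')$ with $g' \neq g^{-1}$ is \define{tight} if
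  $X(g')$ is $Y(g)$ or $\comp{Y(g)}$. A sequence of letters whose consecutive
  pairs are all tight traces a walk along one of the lists $U_0, \ldots,
  U_j$, which can turn around only by using the self-inverse letter at $U_0$.
  So such a sequence has fewer than $L = 2^n$ letters.

  Choose integers $m_g$, one for each letter, which differ pairwise by at
  least $3$, and let $I_g = [m_g - 1, m_g + 1)$. Identify the letter $g$ with
  the transformation
  \[ g(x) = m_g - \frac{1}{x - m_{g^{-1}}}. \]
  This is in $\PSL_2(\Z)$, its inverse is $g^{-1}$, and it maps the
  complement of $I_{g^{-1}}$ onto $I_g$. For $x \in I_{g^{-1}}$, let $g_x =
  g$ and $f(x) = g(x)$. Then $f$ is a bounded-to-one partial Borel function,
  and $g_{f(x)} \neq g_x^{-1}$ whenever both are defined. For each point $x$
  and letter $g$, either $g = g_x$ or $g^{-1} = g_{g(x)}$. So to realize $E$
  by the sets $c^{-1}(i)$, it suffices to find a Borel function $c \colon
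  \P^1(\R) \to n$ such that
  \[ c(x) \in X(g_x) \iff c(f(x)) \in Y(g_x) \quad \text{for all } x \in
  \dom f. \tag{**} \]

  Say $x$ is \define{loose} if $(g_x,g_{f(x)})$ is defined and not tight. We
  claim there is a Borel set $B$ of loose points on which $f$ is injective,
  so that every forward orbit either leaves $\dom f$ or meets $B$. Note that
  if $x$ never leaves $\dom f$, then one of $x, f(x), \ldots, f^{L-1}(x)$ is
  loose. A periodic point is fixed by a nonempty reduced word in the letters.
  Such a word moves $\infty$ into some $I_g$, and so it is not the identity.
  Hence there are only countably many cycles, and we put one loose point from
  each into $B$. On the set of points whose forward orbits are infinite,
  apply Lemma~\ref{recurrent} with $r = 2L$. For each $x$ in the resulting
  set, put the first loose point of its forward orbit into $B$. Then $f$ is
  injective on $B$ by our choice of $r$, which proves the claim.

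  If $x \in B$, then at least one of $Y(g_x)$ and $\comp{Y(g_x)}$ meets both
  $X(g_{f(x)})$ and its complement, since otherwise $(g_x,g_{f(x)})$ would be
  tight. Let $Z(x)$ be the first of the two that does. The complement of
  $\dom f$ contains a ray. Define $c$ there to be any Borel function which
  takes each value on some interval. On $\dom f$, define $c(x)$ together with
  a set $W(x) \in \{X(g_x), \comp{X(g_x)}\}$ by the following recursion.
  \begin{enumerate}
  \item If $x \in B$, then $W(x) = X(g_x)$ exactly when $Z(x) = Y(g_x)$.
  \item If $x \notin B$, then $W(x) = X(g_x)$ exactly when $c(f(x)) \in
  Y(g_x)$.
  \item If $x = f(y)$ for some $y \in B$, then $c(x)$ is the least element of
  $W(x) \cap Z(y)$. Otherwise $c(x)$ is the least element of $W(x)$.
  \end{enumerate}
  In (3) the point $y$ is unique, and the intersection is nonempty by the
  choice of $Z(y)$. The recursion terminates since every forward orbit leaves
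  $\dom f$ or meets $B$, and so $c$ is Borel. If $x \notin B$, then (**)
  holds by (2). If $x \in B$, then $c(f(x)) \in Z(x)$ by (3), and so (**)
  holds by (1).
\end{proof}

\end{document}
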